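\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Cor}[thm]{Corollary}
\newtheorem{Question}[thm]{Question}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Fact}[thm]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\pto}{\rightharpoonup}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\disp}{disp}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Int}{int}

\title[Enumerating homeomorphic simplicial complexes]{Homeomorphism of finite simplicial complexes is computably enumerable}
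\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 57Q05, 03D35. Secondary: 57N80, 57Q25, 03D78, 14P10}

\begin{document}

\begin{abstract}
We prove that there is an algorithm which, given two finite simplicial complexes, halts if and only if they are homeomorphic. There is no restriction on the dimension or on the singularities. Together with Markov's lower bound, this shows that the homeomorphism problem is $\Sigma^0_1$-complete. The proof describes homeomorphisms by a countable family of semialgebraic conditions, and shows that eight rules of inference generate exactly those conditions which some homeomorphism satisfies. We also show that homeomorphic finite complexes are computably homeomorphic, and that homeomorphism of locally compact semialgebraic sets defined over $\Q$ is computably enumerable.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

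\section{Introduction}

Telling whether two finite simplicial complexes are homeomorphic is one of the oldest algorithmic problems in topology. Markov proved in 1958 that no algorithm does this, even for closed $4$-manifolds \cite{Mar58}; see \cite{Poo14} for a survey. His theorem is a lower bound. It does not say whether a homeomorphism, when there is one, can be certified by a finite amount of data.

Computability theory makes this question precise. A set of finite objects is \emph{computably enumerable} (c.e., or $\Sigma^0_1$) if some algorithm halts exactly on its elements. It is \emph{$\Sigma^0_1$-complete} if moreover every c.e.\ set is many-one reducible to it. Markov's construction, applied to a group with $\Sigma^0_1$-complete word problem, reduces every c.e.\ set to the homeomorphism problem. For PL-homeomorphism the matching upper bound is easy, since one can search for isomorphic subdivisions. In dimension at most $3$ this search also detects homeomorphism \cite{Bro69}. In general it does not, as shown by the examples of Milnor \cite{Mil61}, of Kirby and Siebenmann \cite{KS77}, and by the double suspension theorem of Cannon and Edwards \cite{Can79,Edw80}. The homeomorphisms in these examples come from infinite processes, and the definition of the problem only places it in $\Sigma^1_1$.

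Whether homeomorphism of finite complexes is c.e.\ was asked explicitly in \cite{Sal}. The positive results known to us concern manifolds or low dimensions. For example, the problem is decidable for closed $3$-manifolds (see \cite{Kup19}) and for closed simply connected manifolds of dimension at least $5$ \cite{NW99}. For closed manifolds in general, the $\alpha$-approximation theorem \cite{CF79} offers a natural certificate, namely a homotopy equivalence with small tracks. To use it one has to know effectively how small the tracks must be, and it does not apply to singular spaces. To our knowledge, no arithmetical upper bound has been published for arbitrary complexes. We obtain the optimal one.

\begin{thm}\label{thm:A}
The set of pairs of homeomorphic finite simplicial complexes is computably enumerable. Hence it is $\Sigma^0_1$-complete.
\end{thm}

We deduce this from a result which also locates the homeomorphisms.

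\begin{thm}\label{thm:B}
Given finite simplicial complexes $K$ and $L$, a rational PL map $f\colon K\to L$ and a rational $\e>0$, it is semidecidable whether some homeomorphism is at distance less than $\e$ from $f$.
\end{thm}

This in turn gives a substitute for the Hauptvermutung which holds in all dimensions.

\begin{thm}\label{thm:C}
Every homeomorphism between finite simplicial complexes is a uniform limit of computable homeomorphisms with computable inverses. From two homeomorphic complexes one can compute such a homeomorphism.
\end{thm}

As a further consequence, homeomorphism of real affine algebraic sets defined over $\Q$ is c.e.\ (Corollary~\ref{cor:semialg}).

The proof shares a theme with work of Iannella and Weinstein \cite{IW26}. They record a space by countably many rational polyhedra, ordered by the relation ``the closure of one lies in the interior of the other'', and they recover its points as filters. They then adjust a given homeomorphism until it respects the rational data. Their aim is Borel classification, and their adjustment applies to PL-homeomorphisms. We work with graphs of arbitrary homeomorphisms. A \emph{condition} says that a compact piece of the graph lies in a given open set defined over $\Q$. A homeomorphism is recovered from a chain of conditions, each containing the closure of the next. Our adjustment takes the following form: after an arbitrarily small perturbation, a homeomorphism is assembled in finitely many steps from pieces whose existence can be checked.

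The assembly uses classical tools. Theorem~\ref{thm:ext} is a form of the deformation theorem of Edwards and Kirby \cite{EK71} and Siebenmann \cite{Sie72b}. We reprove it, by their method, because we need computable constants. Using this theorem to patch nearby charts goes back to Cheeger and Kister \cite{CK70}. The study of a singular stratum through bounded and periodic homeomorphisms is due to Anderson and Hsiang \cite{AH76}, and our choice of stratum is the intrinsic one, as in \cite{Kin85}. What is new is the system of rules and the proof that it is complete. In particular, the $\alpha$-approximation theorem is needed only for three spheres, and for each of them at a single scale. The algorithm therefore contains three rational constants which we do not evaluate. This does not affect its existence.

The paper is organized as follows. Section~\ref{sec:top} contains the geometric constructions: wrapping (Section~\ref{ssec:wrap}), extension (Section~\ref{ssec:ext}), patching (Section~\ref{ssec:patch}) and periodic approximation (Section~\ref{ssec:cones}). In Section~\ref{sec:eff} we introduce conditions and rules, and we prove that the rules are sound and complete. Section~\ref{sec:final} derives the theorems above and lists some questions.

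\section{Approximation without algorithms}\label{sec:top}

In this section computability enters only through the size of certain constants. The two results used later for assembling homeomorphisms are Propositions~\ref{prop:patch} and~\ref{prop:periodic}.

\subsection{Notation}

We identify a complex with its realization. We write $|\cdot|$ for the maximum norm and $\|\cdot\|$ for the Euclidean norm. Products of lines and circles carry the maximum metric, and $B(z,r)$ is the closed ball. We put $\T=\R/8\Z$.

An \textbf{open embedding} $h\colon X\pto Y$ is a homeomorphism from an open set $\dom h\subset X$ onto an open set $\ran h\subset Y$. Compositions have their natural domains. If $X=Y$, then $\disp h$ is the supremum of the distances from $x$ to $h(x)$. For compact $E\subset\dom h$ and connected $V\subset Y$,
\begin{equation}\label{eq:cover}
V\cap h(E)\ne\varnothing\ \text{ and }\ V\cap h(\partial E)=\varnothing\quad\Longrightarrow\quad V\subset h(E),
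\end{equation}
because $V\cap h(E)=V\cap h(\Int E)$ is closed and open in $V$.

A \textbf{cubical set} is a union of closed cubes, of any dimensions, of the integer grid of $\R^N$. A \textbf{cone} is a non-empty union $Q$ of closed coordinate orthants, of any dimensions. Thus $\{0\}$, $\R^m$ and products of cones are cones. We put $Q(t)=Q\cap B(0,t)$. The \textbf{link} of $Q$ is the finite cubical set $\{q\in Q:|q|=1\}$, of dimension $\dim Q-1$. The \textbf{cone over} a simplicial complex with vertices $1,\dots,N$ is the union of the orthants spanned by its simplexes. Its link is semialgebraically homeomorphic to the complex.

Near a point of an open $i$-cube, a cubical set $K$ agrees with $\R^i\times Q$, up to a translation and a permutation of coordinates. Here $Q$ is a cone with $\dim Q\le\dim K-i$.

In Sections~\ref{ssec:wrap}--\ref{ssec:patch}, $O(\delta)$ denotes a quantity bounded by $C\delta$, and ``$\delta$ is small'' means $\delta\le 1/C$. The integer $C$ is always \emph{computable from the ambient dimension alone}. It is obtained, by recursion on dimensions, from the Lipschitz constants of the explicit maps in the proofs.

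\begin{Lemma}\label{lem:cover}
Let $X=G\times K$, where $K$ is a cubical set and $G$ is a product of lines and of circles of length at least $3$. Let $h\colon X\pto X$ satisfy $\disp h\le\delta$, where $0<\delta<1/4$. If $\dom h$ contains the closed $3\delta$-ball of $X$ around $y$, then $y\in\ran h$.
\end{Lemma}
\begin{proof}
Round to the nearest integer each $K$-coordinate of $y$ which is within $\delta$ of an integer. The closed $\delta$-ball $V$ of $X$ around $y$ is star-shaped about the resulting point, so it is connected. It contains $h(y)$. Apply \eqref{eq:cover} with $E$ the $3\delta$-ball.
\end{proof}

\subsection{Wrapping}\label{ssec:wrap}

\begin{Def}
Let $F$ and $F'$ be locally compact metrizable spaces with continuous maps to $\R^N$, and let $G=\T^a\times\R^b$. The \textbf{position} of a point of $G\times F$ or $G\times F'$ is its image in $G\times\R^N$. Let $(G\times F)(r)$ be the set of points whose position has all its non-circular coordinates in $[-r,r]$. An \textbf{$(r,\delta)$-map} is an open embedding $G\times F\pto G\times F'$ which changes positions by at most $\delta$, whose domain contains $(G\times F)(r)$, and whose range contains $(G\times F')(r)$.
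\end{Def}

We need two cases: $F=F'\subset\R^N$, and $F,F'$ compact with $N=0$. The next lemma is the familiar wrapping construction (compare \cite{Sie72b}). By the \textbf{lift} of a map which moves torus coordinates by less than $1$ we mean the lift with the same property.

\begin{Lemma}[Wrapping]\label{lem:wrap}
Let $h\colon\R^k\times F\pto\R^k\times F'$ be a $(10,\delta)$-map with $\delta$ small. Then there is a $(9,O(\delta))$-map $\hat h\colon\T^k\times F\pto\T^k\times F'$ whose lift agrees with $h$ at those points of $(\R^k\times F)(9)$ which lie over $[-1,1]^k$. If $F=F'$ and $h$ fixes all points of its domain over a set $F_0\subset F$, then so does $\hat h$.
\end{Lemma}
\begin{proof}
We replace the lines by circles one at a time. So let $h\colon Z\times\R\pto Z'\times\R$ be an $(r,\delta)$-map with $9\le r\le10$. We construct an $(r-O(\delta),O(\delta))$-map $Z\times\T\pto Z'\times\T$.

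Homeomorphisms of $\R$ act on both spaces through the last coordinate $t$. Let $\omega(t)=t+8$. Fix two PL homeomorphisms $s$ and $c$ of $\R$ with finitely many pieces, such that:
\begin{itemize}
\item $s$ is supported in $[-7,7]$ and equals $\omega$ on $[-5,-3]$;
\item $c$ is the identity on $[3,5]$ and maps $[-8,8]$ onto $[2,6]$.
\end{itemize}
The commutator $\kappa_0=shs^{-1}h^{-1}$ and its inverse are defined on $(Z'\times\R)(r-2\delta)$. They change positions by $O(\delta)$ and fix the points with $|t|\ge15/2$. Extend them by the identity to all values of $t$. Then $\kappa=c\kappa_0c^{-1}$ changes positions by $O(\delta)$ and fixes the points with $t\notin[2,6]$. Put $H=\kappa h$. On $(Z\times\R)(r-O(\delta))$ we have
\[
H=h\ \text{ where }t\le\tfrac32,\qquad H=shs^{-1}=\omega h\omega^{-1}\ \text{ where }|t-4|\le\tfrac12 .
\]
Hence $H\omega=\omega H$ where $|t+4|\le1/2$. So the restriction of $H$ to $|t|\le9/2$ extends to a map $\tilde H$ which commutes with $\omega$. We take its domain to be $U\times\R$, where $U\subset Z$ is the open set on which the non-circular coordinates have absolute value less than $r-O(\delta)$.

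The map $\tilde H$ is a local homeomorphism and changes positions by $O(\delta)$. If two points have the same image, then their $t$-coordinates differ by less than $1/2$. After applying a power of $\omega$, both lie in $|t|\le9/2$, where $\tilde H=H$ is injective. So $\tilde H$ is injective. The formula $H^{-1}=h^{-1}\kappa^{-1}$ shows that its range contains the points of $(Z'\times\R)(r-O(\delta))$ with $|t|\le4$, and hence all their translates by powers of $\omega$. Thus $\tilde H$ descends to the required map. The last statement holds because $s$ and $c$ do not change the $F$-coordinate.
\end{proof}

\subsection{Extension of small embeddings}\label{ssec:ext}

\begin{thm}[Extension with computable constants]\label{thm:ext}
Let $X=G\times K$, where $K\subset\R^N$ is a cubical set and $G$ is a product of lines and circles $\R/P\Z$ with integers $P\ge3$. Put $n=\dim G+N$. Let $B$ be a union of closed grid cubes of $X$. Let $h\colon X\pto X$ have the open $1$-neighbourhood of $B$ as its domain, and suppose that $\disp h\le\delta$ with $\delta$ small. Then there is a homeomorphism $g$ of $X$ such that:
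\begin{enumerate}[label=\upshape(\roman*)]
\item $g=h$ on $B$, and $\disp g=O(\delta)$;
\item every point moved by $g$ is within $1$ of $B$, and within $n+1$ of a point moved by $h$.
\end{enumerate}
\end{thm}
\begin{proof}
We use induction on $d=\dim K$, for all $n$ at once. The constants for $(n,d)$ will be computed from those for $(n+1,d-1)$. We first treat a single handle.

\begin{claim}\label{cl:handle}
Let $X_0=\R^i\times\R^k\times Q\subset\R^n$, with coordinates $(u,x,q)$, where $Q$ is a cone of dimension at most $d$. Let $h\colon X_0\pto X_0$ be a $(10,\delta)$-map with $\delta$ small, which fixes the points with $|u|\ge1$. Then there is a homeomorphism $g$ of $X_0$, supported in $X_0(3)$, such that $\disp g=O(\delta)$ and $g=h$ on $X_0(9)\cap\{|x|\le1,\ |q|\le1\}$.
\end{claim}
\begin{proof}
Lemma~\ref{lem:wrap} gives a $(9,O(\delta))$-map $\hat h$ of $\R^i\times\T^k\times Q$ which fixes the points with $|u|\ge1$. Extend it by the identity to all values of $u$.

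We first cut $\hat h$ off in the direction of $Q$. If $Q=\{0\}$, put $g_2=\hat h$. Otherwise let $L$ be the link of $Q$. The map $q\mapsto(|q|,q/|q|)$ is bi-Lipschitz on $1\le|q|\le3$. It places this part of our space in $\R^i\times\T^k\times\R\times L$. Multiply all coordinates by $M=n+4$, and apply the induction hypothesis to the set given, before scaling, by $|u|\le2$ and $\bigl||q|-2\bigr|\le1/M$. We obtain a homeomorphism $g_1$ with $\disp g_1=O(\delta)$, supported in $\{|u|\le2,\ 3/2\le|q|\le5/2\}$. It agrees with $\hat h$ on the whole band $\bigl||q|-2\bigr|\le1/M$, since both maps are the identity for $|u|\ge2$.

Let $g_2$ be $\hat h$ on $|q|\le2$ and $g_1$ on $|q|\ge2$. This is a local homeomorphism with displacement $O(\delta)$. Two points with the same image are so close that $g_2$ agrees at both of them with $\hat h$, or at both with $g_1$. So $g_2$ is injective. It is onto by Lemma~\ref{lem:cover}.

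The lift $g_3$ of $g_2$ is a homeomorphism of $X_0$ with displacement $O(\delta)$, supported in $W=\{|u|\le2,\ |q|\le3\}$. It agrees with $h$ on the set in the claim. It remains to compress the $x$-direction. Let $\Phi$ be the identity for $|x|\le2$, and let
\[
\Phi(u,x,q)=\Bigl(\frac{2u}{|x|},\ \Bigl(3-\frac2{|x|}\Bigr)\frac{x}{|x|},\ \frac{2q}{|x|}\Bigr)\qquad\text{for }|x|\ge2 .
\]
This is a homeomorphism of $X_0$ onto $\{|x|<3\}$. If $a=(u,x,q)$ and $a'$ lie in $W$ and $|a-a'|\le1$, then $|\Phi(a)-\Phi(a')|\le C|a-a'|/(1+|x|)$ for an absolute constant $C$. So the displacement of $\Phi g_3\Phi^{-1}$ is $O(\delta)$, and it tends to $0$ as $|x|\to3$. The same holds for the inverse. The extension of $\Phi g_3\Phi^{-1}$ by the identity is the required $g$.
\end{proof}

Put $r_i=48^{-i}/4$. We construct embeddings $h_0=h,h_1,\dots,h_{n+1}$ with the same domain and with displacement $O(\delta)$, such that $h_i$ is the identity on the closed $r_i$-neighbourhood of the $(i-1)$-skeleton of $B$.

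Suppose that $h_i$ is given, and let $e$ be an $i$-cube of $B$. Use coordinates $u$ along $e$, centred at its midpoint, and coordinates $y$ normal to $e$. Let
\[
R_e=X\cap\{|u|\le\tfrac12-\tfrac{r_i}2,\ |y|\le\tfrac{r_i}4\}.
\]
These sets are pairwise disjoint, have diameter at most $1$, and miss the open $r_i/2$-neighbourhood of the $(i-1)$-skeleton. Rescale $y$ linearly so that $r_i/4$ becomes $12$. Rescale each $u$-coordinate by the odd PL map which takes $\frac12-r_i$ to $1$ and $\frac12-\frac{r_i}2$ to $12$. This identifies $R_e$ with $X_0(12)$, where $X_0$ is as in Claim~\ref{cl:handle}: the factor $\R^k$ consists of the normal directions in $G$, and $Q$ comes from $K$.

By Lemma~\ref{lem:cover}, the restriction of $h_i$ to the interior of $X_0(11)$ is a $(10,O(\delta))$-map. It fixes the points with $|u|\ge1$. So the claim gives a homeomorphism supported in the interior of $R_e$ which agrees with $h_i$ on the part of $R_e$ where originally $|y|\le r_{i+1}$. If $h_i$ is the identity on $R_e$, we choose this homeomorphism to be the identity. Let $g_i$ be the product of these homeomorphisms over all $e$, and put $h_{i+1}=g_i^{-1}h_i$.

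A point within $r_{i+1}$ of $e$ either lies in $R_e$ or is at distance less than $r_i/2$ from $\partial e$. In both cases $h_{i+1}$ fixes it. This completes the construction. The map $g=g_0g_1\cdots g_n$ satisfies (i). It satisfies (ii) because each of the $n+1$ stages enlarges the set of moved points by at most~$1$.
\end{proof}

\subsection{Patching}\label{ssec:patch}

\begin{Def}
Let $X\subset\R^N$ and $A\subset\R^N$, and let $\f$ be a map from a subset of a topological space $Y$ to $\R^N$. An open embedding $f\colon X\pto Y$ is \textbf{$\delta$-controlled over $A$} (by $\f$) if
\[
X\cap A\subset\dom f,\qquad \f^{-1}(A)\subset\ran f\subset\dom\f,
\]
and $|\f(f(x))-x|\le\delta$ for all $x\in\dom f$.
\end{Def}

It is essential below that the constant does not depend on the number of pieces.

\begin{Prop}[Patching]\label{prop:patch}
There is a computable integer function $\Lambda\ge2$ with the following property. Let $X\subset\R^N$ be a cubical set, let $\f$ be as above, and let $F\subset\Z^N$ be finite. Suppose that for each $z\in F$ some open embedding $X\pto Y$ is $1/\Lambda(N)$-controlled over $B(z,2)$. Then some open embedding $X\pto Y$ is $1$-controlled over $\bigcup_{z\in F}B(z,1)$.
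\end{Prop}
\begin{proof}
We begin with two pieces. Let $A_1$ and $A_2$ be unions of grid $N$-cubes, and write $A^r$ for the closed $r$-neighbourhood of $A$. Suppose that $f_1$ and $f_2$ are $\delta$-controlled over $A_1^4$ and $A_2^4$, with $\delta$ small. Then $f_2^{-1}f_1$ is defined on $X\cap A_1^3\cap A_2^3$ and has displacement at most $2\delta$. By Theorem~\ref{thm:ext}, it agrees on $X\cap A_1^2\cap A_2^2$ with a homeomorphism $g$ of $X$ such that $\disp g=O(\delta)$. Define
\[
h=f_1\ \text{ on }X\cap\Int A_1^1,\qquad h=f_2g\ \text{ on }X\cap\Int A_2^1 .
\]
This is a well-defined local homeomorphism, and $|\f(h(x))-x|=O(\delta)$. If $f_1(x)=f_2g(x')$ with $x\in A_1^1$ and $x'\in A_2^1$, then $|x-x'|=O(\delta)$. So $x\in A_1^2\cap A_2^2$, whence $f_2g(x)=f_2g(x')$ and $x=x'$. Thus $h$ is injective. If $\f(y)\in A_1$, then $f_1^{-1}(y)\in\Int A_1^1$. If $\f(y)\in A_2$, then $g^{-1}f_2^{-1}(y)\in\Int A_2^1$. So $h$ is $O(\delta)$-controlled over $A_1\cup A_2$.

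Now suppose that the given embeddings are $\delta$-controlled. Restrict the one belonging to $z$ to the open ball of radius $2+1/4$ around $z$. Colour the points of $F$ by their residues modulo $5$. Embeddings of the same colour have disjoint domains and, by the control, disjoint ranges. So their union is one embedding, controlled over the union of their balls. Multiply all coordinates by $M=4\cdot5^N$ and add the colours one at a time, using the first paragraph. Each step decreases the radii of the balls by $4/M$ in the original scale. After at most $5^N$ steps we have an embedding which is $O(\delta)$-controlled over $\bigcup_z B(z,1)$. This determines $\Lambda(N)$.
\end{proof}

\subsection{Cones and periodic homeomorphisms}\label{ssec:cones}

The first lemma is the uniqueness of open cone neighbourhoods \cite{Kwu64}, with a small addition.

\begin{Lemma}\label{lem:germ}
Let $Q$ and $Q'$ be cones, let $j\ge0$, and let $h\colon\R^j\times Q\pto\R^j\times Q'$ satisfy $h(0)=0$. Then some homeomorphism $b\colon\R^j\times Q\to\R^j\times Q'$ agrees with $h$ near $0$. If $h$ is the identity near $0$ on $Z=\R^j\times\{0\}$, then $b$ can be chosen to be the identity on $Z$.
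\end{Lemma}
\begin{proof}
Write $K=\R^j\times Q$ and $K'=\R^j\times Q'$. Choose $0<t_1<t_2<\cdots$ converging to $t_\infty$, with $K(t_\infty)\subset\dom h$. We construct open embeddings $h_1=h,h_2,\dots$ such that $h_{i+1}=h_i$ on $K(t_i)$ and $h_{i+1}(K(t_{i+1}))\supset K'(i)$.

Given $h_i$, put $E=h_i(K(t_{i+1}))$. Choose $r>0$ with $K'(2r)\subset E$, and $t>0$ with $h_i(K(t))\subset K'(r)$. Let $s$ be a radial homeomorphism of $K$, supported in the interior of $K(t_{i+1})$, with $s(K(t_i))\subset K(t)$. Extend $u=h_ish_i^{-1}$ by the identity outside $E$. Let $w$ be a radial homeomorphism of $K'$ which is the identity on $K'(r)$ and maps $K'(2r)$ onto a set $K'(R)\supset E\cup K'(i)$. Then $h_{i+1}=u^{-1}wuh_i$ is as required.

The limit of the $h_i$ is a homeomorphism from the interior of $K(t_\infty)$ onto $K'$. Composing it with a radial homeomorphism from $K$ onto that interior, equal to the identity near $0$, gives $b$.

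For the last statement, shrink the domain so that $h(x)\in Z$ if and only if $x\in Z$. All the maps above then preserve $Z$, so $b(Z)=Z$. Replace $b$ by $((b|_Z)^{-1}\times\id)\circ b$. This does not change it near $0$.
\end{proof}

\begin{Def}\label{def:sharp}
For a cone $Q$ and $m\ge1$, let
\[
\Sigma_m(Q)=\{(u,q)\in\R^m\times Q:\|u\|^2+\|q\|^2=1\}.
\]
Stereographic projection identifies $\Sigma_m(Q)$ with the one-point compactification of $\R^{m-1}\times Q$. The sphere $S^{m-1}=\{q=0\}$ corresponds to the compactification of $\R^{m-1}\times\{0\}$. If $Q\ne\{0\}$ has link $L$, we also identify $\Sigma_m(Q)\setminus S^{m-1}$ with $\R^m\times L$ by $(u,q)\mapsto(u/|q|,q/|q|)$. When $\|x\|$ is large, $(x,l)$ is close to $x/\|x\|\in S^{m-1}$.

Let $Q'\neq\{0\}$ be another cone, with link $L'$. A homeomorphism $p\colon\T^m\times L\to\T^m\times L'$ is \textbf{short} if it moves the torus coordinate by less than $1$. Its lift then extends, by the identity on $S^{m-1}$, to a homeomorphism $p^\sharp\colon\Sigma_m(Q)\to\Sigma_m(Q')$.
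\end{Def}

The radial rescaling in the next proof is the usual passage from continuous to bounded control; compare \cite{ACFP94}.

\begin{Prop}[Periodic approximation]\label{prop:periodic}
Let $Q,Q'\ne\{0\}$. Every homeomorphism $b\colon\Sigma_m(Q)\to\Sigma_m(Q')$ which is the identity on $S^{m-1}$ is a uniform limit of homeomorphisms $(\rho')^{-1}p^\sharp\rho$, where $p$ is short and $\rho,\rho'$ are semialgebraic self-homeomorphisms.
\end{Prop}
\begin{proof}
Write $b(x,l)=(x',l')$. Let $\e>0$ be small, and let $M$ be an integer with $M\e\ge12\sqrt m$. By the continuity of $b$ and $b^{-1}$ along $S^{m-1}$, we can choose $0=r_0<r_1<\dots<r_M$ with $r_1\ge1/\e$ such that:
\begin{itemize}
\item if $i<M$ and $\min(\|x\|,\|x'\|)\le r_i$, then $\max(\|x\|,\|x'\|)<r_{i+1}$;
\item if $\|x\|\ge r_1$, then the directions of $x$ and $x'$ differ by less than $\e$.
\end{itemize}
Let $\varrho$ be a PL homeomorphism of $[0,\infty)$, with finitely many pieces, such that $\varrho(r_i)=i\e$. The map $x\mapsto\varrho(\|x\|)x/\|x\|$ induces semialgebraic self-homeomorphisms $\rho$ of $\Sigma_m(Q)$ and $\rho'$ of $\Sigma_m(Q')$.

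Consider $b_1=\rho'b\rho^{-1}$ at points where the $\R^m$-coordinate of the point or of its image has norm less than $11\sqrt m$. It changes this norm by at most $2\e$. It changes the direction by less than $\e$, except at points where both norms are at most $2\e$. So it restricts to a $(10,O(\e))$-map $\R^m\times L\pto\R^m\times L'$. By Lemma~\ref{lem:wrap} there is a homeomorphism $p\colon\T^m\times L\to\T^m\times L'$ which moves the torus coordinate by $O(\e)$, and whose lift equals $b_1$ over $[-1,1]^m$.

Put $b'=(\rho')^{-1}p^\sharp\rho$. Then $b'(x,l)=b(x,l)$ if $\varrho(\|x\|)\le1$. Otherwise the $\R^m$-coordinates of $b(x,l)$ and $b'(x,l)$ both have norm at least $r_1\ge1/\e$, and their directions are within $O(\e)$ of $x/\|x\|$. So $b'$ converges uniformly to $b$ as $\e\to0$.
\end{proof}

\section{Effectiveness of the approximations}\label{sec:eff}

\subsection{Basic definitions and classical facts}

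\emph{Semialgebraic} sets and maps may have arbitrary real coefficients. They are \textbf{definable} if they are given by first-order formulas of the real field without parameters. A \textbf{space} is a locally closed definable subset of some $\R^N$, coded by a formula. Spaces are locally compact and locally connected. We realize $\T$ as the boundary of a square of side $2$. Then the covering map $\R\to\T$ is definable on every bounded interval with rational endpoints.

\begin{Fact}[\cite{Tar51,BCR98}]\label{fact:tarski}
The theory of the real field is decidable. Every compact space is definably homeomorphic to a finite simplicial complex, and is a semialgebraic neighbourhood retract. Every space has a definable one-point compactification.
\end{Fact}

Thus properties such as compactness, openness, inclusion, continuity and injectivity are decidable for definable objects. The existence of a semialgebraic object with such properties is c.e.: one runs through all formulas and quantifies over their parameters.

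\begin{Fact}[\cite{Can79,Edw80,GS80}; \cite{MT07} for $n=4$]\label{fact:mfd}
A polyhedron is a topological $n$-manifold if and only if it is a homology $n$-manifold and, when $n\ge3$, the link of each point is simply connected. For $n\le3$ it is then a PL manifold.
\end{Fact}

For a finite complex, the homology of the links is computable and their simple connectivity is c.e. Hence the class of compact spaces which are closed $n$-manifolds is c.e., uniformly in $n$.

A map $f\colon M\to S^n$ is a \textbf{$\delta$-equivalence} if there are a map $g\colon S^n\to M$ and homotopies $fg\simeq\id$ and $gf\simeq\id$, such that the tracks of the first homotopy, and the $f$-images of the tracks of the second, have diameter less than $\delta$. It is a \textbf{semialgebraic $\delta$-equivalence} if all these maps can be chosen semialgebraic.

\begin{Fact}\label{fact:approx}\leavevmode
\begin{enumerate}[label=\upshape(\alph*)]
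\item For $n\le3$ and for $n\ge7$, every homeomorphism of $\R^n$ is a locally uniform limit of PL homeomorphisms \cite{Moi77,Con63,Kir69}.
\item Let $n\ge4$ and $\e>0$. There is $\delta>0$ such that every $\delta$-equivalence from a closed $n$-manifold to $S^n$ is at distance less than $\e$ from a homeomorphism (\cite{CF79} for $n\ge5$, \cite{FW91} for $n=4$).
\item Let $n\ge5$. A map between closed $n$-manifolds whose fibres are contractible polyhedra is a uniform limit of homeomorphisms \cite{Sie72a}.
\end{enumerate}
\end{Fact}

\begin{Lemma}\label{lem:W}
Let $Q$ be a cone of dimension at least $6$ which is a homology manifold. Then there are a compact contractible PL manifold $W$ and an open embedding $c\colon Q\pto Q'$ with $c(0)=0$, where $Q'$ is the cone over $\partial W$.
\end{Lemma}
\begin{proof}
The link $L$ of $Q$ is a homology manifold with the homology of a sphere of dimension at least $5$. In $Q\setminus\{0\}\cong L\times\R$ every link is the suspension of a connected space. So this is a manifold by Fact~\ref{fact:mfd}. Since $H^4(L;\Z/2)=0$, it has a PL structure \cite{KS77}.

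The end at $0$ has a neighbourhood of the form $L\times[0,\infty)$, with $L$ a finite complex. So it is tame and its finiteness obstruction vanishes. By Siebenmann's collaring theorem \cite{Sie65}, which applies in dimension at least $6$, it has a neighbourhood $K\times[0,\infty)$ with $K$ a closed PL manifold. Adding the point $0$ gives $c$, with $Q'$ the cone over $K$. Local homology shows that $K$ is a homology sphere. Finally, a PL homology sphere of dimension at least $5$ bounds a contractible PL manifold \cite{Ker69}.
\end{proof}

\subsection{Conditions}

For a relation $\Gamma\subset X\times Y$ and sets $C\subset X$ and $D\subset Y$, put
\[
\Gamma|_{C,D}=\{(x,y)\in\Gamma: x\in C\text{ or }y\in D\}.
\]
We identify maps with their graphs.

\begin{Def}
A \textbf{condition} from a space $X$ to a space $Y$ is a triple $\sigma=(C,D,\Gamma)$ of definable sets, where $C\subset X$ and $D\subset Y$ are compact and $\Gamma\subset X\times Y$ is open. An open embedding $h\colon X\pto Y$ \textbf{satisfies} $\sigma$ if
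\[
C\subset\dom h,\qquad D\subset\ran h,\qquad h|_{C,D}\subset\Gamma .
\]
The condition is \textbf{realizable} if some open embedding satisfies it.
\end{Def}

The set $h|_{C,D}$ is compact, so it has arbitrarily thin definable open neighbourhoods. We write $h_i\to h$ if each compact subset of $\dom h$ is eventually contained in $\dom h_i$ and the convergence is uniform on it.

\begin{Lemma}\label{lem:open}
If $h_i\to h$ are open embeddings and $h$ satisfies $\sigma$, then $h_i$ satisfies $\sigma$ for all large $i$.
\end{Lemma}
\begin{proof}
The requirements over $C$ are clear. Given $y=h(x)\in D$, choose a compact neighbourhood $E$ of $x$ over which the graph of $h$ lies in $\Gamma$. Choose a connected neighbourhood $V$ of $y$ whose closure misses $h(\partial E)$. For large $i$, the graph of $h_i$ over $E$ lies in $\Gamma$, and $V\subset h_i(E)$ by \eqref{eq:cover}. Finitely many such $V$ cover $D$.
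\end{proof}

\begin{Def}
Let $X\subset\R^N$, and let $\f$ be a map from a subset of $Y$ to $\R^N$. The triple $(\f,A,\eta)$ \textbf{forces} $(C,D,\Gamma)$ if $C\subset A$, $D\subset\f^{-1}(A)$ and
\[
\{(x,y)\in X\times\dom\f:|\f(y)-x|\le\eta\}\big|_{C,D}\subset\Gamma .
\]
For finite $F\subset\Z^N$ and an integer $q\ge1$, put $A(F,q)=\bigcup_{z\in F}B(z/q,1/q)$.
\end{Def}

An embedding which is $\eta$-controlled over $A$ satisfies every condition forced by $(\f,A,\eta)$.

\subsection{Rules of inference}

Identify $S^n$ with $\R^n\cup\{\infty\}$. For $n\in\{4,5,6\}$ fix $\e_n>0$ with the following property: if two points of $S^n$ are at distance less than $\e_n$ and one lies in $[-3,3]^n$, then both lie in $\R^n$ and differ by at most $1/\Lambda(n)$. Fix a rational $\delta_n$ given by Fact~\ref{fact:approx}(b) for $\e_n$.

\begin{Def}
A condition is \textbf{derivable} if it is obtained by finitely many applications of the following rules.
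\begin{enumerate}[label=\upshape(R\arabic*),leftmargin=2.6pc]
\item\label{R1} Infer any condition which a semialgebraic open embedding satisfies.

\item\label{R2} From $(C,D,\Gamma)$ infer $(D,C,\Gamma^{-1})$.

\item\label{R3} From $(C_1,D_1,\Gamma_1)$ from $X$ to $Y$, and $(C_2,D_2,\Gamma_2)$ from $Y$ to $Z$, infer $(C_1,D_2,\Gamma)$, provided that
\[
\Gamma_1[C_1]\subset C_2,\qquad\Gamma_2^{-1}[D_2]\subset D_1,\qquad(\Gamma_2\circ\Gamma_1)|_{C_1,D_2}\subset\Gamma .
\]

\item\label{R4} From $(C_1,D_1,\Gamma_1)$ from $X$ to $Y$, infer a condition $(C,D,\Gamma)$ from $X\times Z$ to $Y\times Z$, provided that
\[
C\subset C_1\times Z,\qquad D\subset D_1\times Z,\qquad(\Gamma_1\times\id_Z)|_{C,D}\subset\Gamma .
\]

\item\label{R5} Let $X\subset\R^N$ be a finite cubical set, let $E\subset Y$ be compact and definable, and let $\f\colon E\to\R^N$ be continuous and definable. Put
\[
\Delta=\{(x,y)\in X\times\Int E:|\f(y)-x|<1/(q\Lambda(N))\}
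\]
and $B_z=B(z/q,2/q)$. From the conditions $(X\cap B_z,\f^{-1}(B_z),\Delta)$ for all $z\in F$, infer any condition forced by $(\f,A(F,q),1/q)$.

\item\label{R6} Let $Q,Q',L,L',m$ be as in Definition~\ref{def:sharp}, and let $R$ be a positive integer. Suppose that in every pair in $\Gamma_1$ the torus coordinates are at distance less than $1$. Let $\Delta\subset\Sigma_m(Q)\times\Sigma_m(Q')$ consist of the diagonal of $S^{m-1}$ and of those pairs $((x,l),(x',l'))$ with $|x-x'|<1$ which either project into $\Gamma_1$ or have $|x|\ge R$. From $(\T^m\times L,\T^m\times L',\Gamma_1)$ infer $(C,D,\Gamma)$, provided that $\Delta|_{C,D}\subset\Gamma$.

\item\label{R7} Let $\pi\colon M\to M'$ be a definable continuous surjection between spaces which are closed $n$-manifolds, $n\ge5$. Suppose that its fibres admit a semialgebraic family of contractions. For a condition $\sigma=(C,D,\Gamma)$ from $M'$ to $Y$, put $\pi^*\sigma=(\pi^{-1}(C),D,(\pi\times\id)^{-1}(\Gamma))$. From $\pi^*\sigma$ infer $\sigma$.

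\item\label{R8} Let $n\in\{4,5,6\}$, let the space $M$ be a closed $n$-manifold, and let $f\colon M\to S^n$ be continuous and definable. Put $\lambda_z(x)=qx-z$ and $\lambda_z(\infty)=\infty$. Suppose that $\lambda_zf$ is a semialgebraic $\delta_n$-equivalence for every $z\in F$. Infer any condition from $\R^n$ to $M$ which is forced by $(f|_{f^{-1}(\R^n)},A(F,q),1/q)$.
\end{enumerate}
\end{Def}

\begin{Prop}[Soundness]\label{prop:sound}
The set of derivable conditions is c.e., and every derivable condition is realizable.
\end{Prop}
\begin{proof}
The instances of each rule form a c.e.\ set, by Facts~\ref{fact:tarski} and~\ref{fact:mfd} and the computability of $\Lambda$. So the derivable conditions form a c.e.\ set. We check that each rule preserves realizability.

For \ref{R1}--\ref{R4}, use the given embedding, the inverse, the composition and the product with the identity, respectively. For \ref{R5}, take an embedding satisfying the premise for $z$, and restrict it to the open set over which its graph lies in $\Delta$. It is then $1/(q\Lambda(N))$-controlled over $B_z$. Multiply coordinates by $q$ and apply Proposition~\ref{prop:patch}. In \ref{R6}, an embedding $p$ which satisfies the premise is a short homeomorphism, and the graph of $p^\sharp$ lies in $\Delta$.

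For \ref{R7}, Fact~\ref{fact:approx}(c) gives homeomorphisms $\pi_i$ converging uniformly to $\pi$. Let $g$ satisfy $\pi^*\sigma$. Choose a compact neighbourhood $E\subset\dom g$ of $\pi^{-1}(C)\cup g^{-1}(D)$ such that $(\pi(a),g(a))\in\Gamma$ for all $a\in E$. For large $i$ we have $\pi_i^{-1}(C)\subset E$, and $(\pi_i(a),g(a))\in\Gamma$ for all $a\in E$. So $g\pi_i^{-1}$ satisfies $\sigma$.

For \ref{R8}, choose homeomorphisms $g_z\colon M\to S^n$ at distance less than $\e_n$ from $\lambda_zf$. By the choice of $\e_n$, the map $x\mapsto g_z^{-1}(x-z)$, defined for $|x-z|<3$, is $1/\Lambda(n)$-controlled over $B(z,2)$ by $qf$. Proposition~\ref{prop:patch}, followed by rescaling, gives an embedding $\R^n\pto M$ which is $1/q$-controlled over $A(F,q)$ by $f$.
\end{proof}

\subsection{Accessible embeddings}

\begin{Def}
An open embedding between spaces is \textbf{accessible} if every condition which it satisfies is derivable. It is \textbf{accessible near $x$} if its restriction to some open neighbourhood of $x$ is accessible.
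\end{Def}

\begin{Lemma}\label{lem:closure}\leavevmode
\begin{enumerate}[label=\upshape(\alph*)]
\item Semialgebraic open embeddings are accessible. Accessibility is preserved by restrictions, limits, inverses, compositions, and products with the identity of a space.
\item An open embedding which is accessible near each point of its domain is accessible.
\item If $p$ is a short accessible homeomorphism, then $p^\sharp$ is accessible.
\item Let $\pi\colon M\to M'$ be as in \ref{R7}. If every open embedding $M\pto Y$ is accessible, then so is every open embedding $M'\pto Y$.
\item Let $n\in\{4,5,6\}$, let $M$ be a space, and let $H\colon S^n\to M$ be a homeomorphism. Then $H|_{\R^n}$ is accessible.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) Semialgebraic embeddings and inverses are covered by \ref{R1} and \ref{R2}. Restrictions are trivial, and limits are covered by Lemma~\ref{lem:open}. Suppose that $h_2h_1$ satisfies $(C_1,D_2,\Gamma)$. Let $C_2\subset\dom h_2$ and $D_1\subset\ran h_1$ be compact definable neighbourhoods of $h_1(C_1)$ and $h_2^{-1}(D_2)$. By compactness, the provisos of \ref{R3} hold if $\Gamma_i$ is a sufficiently thin neighbourhood of $h_i|_{C_i,D_i}$ for $i=1,2$. Products are handled in the same way by \ref{R4}, with $C_1$ and $D_1$ the projections of $C$ and $D$.

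(b) Let $h\colon X\pto Y$ satisfy $\sigma=(C,D,\Gamma)$, and put $C'=C\cup h^{-1}(D)$. A compact definable neighbourhood of $C'$ is semialgebraically homeomorphic to a finite cubical set. By (a) we may therefore assume that $X\subset\R^N$ is a finite cubical set.

Choose a compact definable neighbourhood $E\subset\ran h$ of $h(C')$. Let $F$ be the set of $z\in\Z^N$ within distance $2$ of $qC'$, so that $A(F,q)$ contains the $1/q$-neighbourhood of $C'$. For large $q$, compactness gives the following:
\begin{itemize}
\item $(h^{-1}|_E,A(F,q),2/q)$ forces $\sigma$;
\item for each $z\in F$, the set $X\cap B(z/q,3/q)$ lies in an open subset of $h^{-1}(\Int E)$ on which $h$ is accessible.
\end{itemize}
Let $\f\colon E\to\R^N$ be a polynomial map with rational coefficients, at distance less than $1/(q\Lambda(N))$ from $h^{-1}$. Then $(\f,A(F,q),1/q)$ forces $\sigma$. The premise of \ref{R5} for $z$ is satisfied by the accessible restriction of $h$ just mentioned. So $\sigma$ is derivable.

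(c) Let $p^\sharp$ satisfy $(C,D,\Gamma)$. As $R\to\infty$, the pairs with $|x|\ge R$ and $|x-x'|<1$ approach the diagonal of $S^{m-1}$, which lies in the graph of $p^\sharp$. So for large $R$, those of them which lie over $C$ or $D$ belong to $\Gamma$. Fix such an $R$. The proviso of \ref{R6} then holds if $\Gamma_1$ is a sufficiently thin neighbourhood of the graph of $p$.

(d) Let $h\colon M'\pto Y$ satisfy $\sigma$, and let homeomorphisms $\pi_i$ converge to $\pi$. Consider the pairs $(\pi(a),h\pi_i(a))$ with $\pi(a)\in C$ or $h\pi_i(a)\in D$. For large $i$ they are defined and uniformly close to $h|_{C,D}$. So $h\pi_i$ satisfies $\pi^*\sigma$, and \ref{R7} applies.

(e) Let $H|_{\R^n}$ satisfy $\sigma$. Choose $q$ and $F$ as in (b), so that $(H^{-1},A(F,q),2/q)$ forces $\sigma$. Let $f\colon M\to S^n$ be a definable map close to $H^{-1}$. If it is close enough, then $(f,A(F,q),1/q)$ forces $\sigma$.

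Let $g\colon S^n\to M$ be a semialgebraic map close to $H$. Both $f$ and $g$ can be obtained from polynomial approximations and neighbourhood retractions. Straight segments followed by these retractions give semialgebraic homotopies $fg\simeq\id$ and $gf\simeq\id$, whose tracks are as small as we like. Since $F$ is finite, we can arrange that each $\lambda_zf$ is a semialgebraic $\delta_n$-equivalence, with homotopy inverse $g\lambda_z^{-1}$. Now \ref{R8} applies.
\end{proof}

\subsection{Euclidean spaces}

\begin{Prop}\label{prop:euclid}
Every open embedding $\R^n\pto\R^n$ is accessible. If a cone $Q$ is a manifold of dimension $n\le6$, then some accessible open embedding $Q\pto\R^n$ is defined at $0$.
\end{Prop}
\begin{proof}
For the first statement, Lemmas~\ref{lem:closure}(b) and~\ref{lem:germ} show that it is enough to consider a homeomorphism of $\R^n$. If $n\in\{4,5,6\}$, extend it to $S^n$ and apply Lemma~\ref{lem:closure}(e). Otherwise apply Fact~\ref{fact:approx}(a), noting that a PL map is semialgebraic on each bounded open cube.

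For the second statement, if $n\le3$ then $Q$ has PL charts by Fact~\ref{fact:mfd}. If $n\in\{4,5,6\}$, then Lemma~\ref{lem:germ} gives a homeomorphism $\R^n\to Q$. It extends to a homeomorphism $S^n\to\Sigma_1(Q)$. Apply Lemma~\ref{lem:closure}(e) and take the inverse.
\end{proof}

\subsection{Arbitrary spaces}

We can now prove the main result of this section.

\begin{thm}[Completeness]\label{thm:complete}
Every open embedding between spaces is accessible.
\end{thm}
\begin{proof}
Every space is locally semialgebraically homeomorphic to a finite cubical set. By Lemma~\ref{lem:closure}(a),(b), it is enough to prove the following statement for each $d$.
\begin{itemize}
\item[$(*)_d$] If $K$ and $K'$ are finite cubical sets of dimension at most $d$, then every open embedding $\R^m\times K\pto\R^{m'}\times K'$ is accessible, for all $m$ and $m'$.
\end{itemize}
The statement $(*)_0$ follows from Proposition~\ref{prop:euclid} and invariance of domain. Let $d\ge1$ and assume $(*)_{d-1}$.

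\begin{claim}\label{cl:fix}
Let $Q$ and $Q'$ be cones of dimension at most $d$. Let $a\colon\R^m\times Q\pto\R^m\times Q'$ be the identity on a neighbourhood of $0$ in $\R^m\times\{0\}$. Then $a$ is accessible near $0$.
\end{claim}
\begin{proof}
If one of the cones is $\{0\}$, then so is the other, and there is nothing to prove. Otherwise let $L$ and $L'$ be their links. By Lemma~\ref{lem:germ} and compactification, $a$ agrees near $0$ with a homeomorphism $b\colon\Sigma_{m+1}(Q)\to\Sigma_{m+1}(Q')$ which is the identity on $S^m$. By Proposition~\ref{prop:periodic}, $b$ is a limit of maps $(\rho')^{-1}p^\sharp\rho$, where
\[
p\colon\T^{m+1}\times L\to\T^{m+1}\times L'
\]
is short. The links have dimension at most $d-1$. So each $p$ is accessible, by $(*)_{d-1}$ and Lemma~\ref{lem:closure}(b). By Lemma~\ref{lem:closure}(a),(c), so is $b$.
\end{proof}

The next claim deals with triangulations of manifolds which need not be combinatorial.

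\begin{claim}\label{cl:mfd}
Let $Q$ be a cone of dimension at most $d$ such that $S=\R^m\times Q$ is a $k$-manifold. Then every open embedding $S\pto\R^k$ defined at $0$ is accessible near $0$.
\end{claim}
\begin{proof}
Two such embeddings differ near $0$ by an open embedding $\R^k\pto\R^k$. By Proposition~\ref{prop:euclid}, it is enough to find one which is accessible near $0$. Note that $Q$ is a homology manifold.

Suppose first that $\dim Q\le5$. If $m=0$, apply Proposition~\ref{prop:euclid}. If $m\ge1$, then $\R\times Q$ is a homology manifold in which every link is a suspension. So it is a manifold by Fact~\ref{fact:mfd}, and its dimension is at most $6$. Apply Proposition~\ref{prop:euclid} to it, and take the product with $\R^{m-1}$.

Suppose now that $\dim Q\ge6$. Take $W$, $Q'$ and $c$ from Lemma~\ref{lem:W}. By Claim~\ref{cl:fix}, the embedding $\id\times c\colon S\pto\R^m\times Q'$ is accessible near $0$. So we only need an accessible chart of the manifold $\R^m\times Q'$ at $0$. Form
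\[
M=\T^m\times\bigl(W\cup(\partial W\times[0,1])\cup W\bigr),\qquad M'=\T^m\times\bigl(Q'(1)\cup W\bigr),
\]
gluing along copies of $\partial W$. Realize these as spaces, and let $\pi\colon M\to M'$ be the definable map which collapses the first copy of $W$ to the vertex of $Q'$ and is otherwise injective. Both $M$ and $M'$ are closed $k$-manifolds with $k\ge6$. Each fibre of $\pi$ is a point or a copy of $W$, so $\pi$ is as in \ref{R7}.

Since $M$ is a PL manifold, it has semialgebraic charts. So every open embedding $M\pto\R^k$ is accessible, by Proposition~\ref{prop:euclid} and Lemma~\ref{lem:closure}(b). By Lemma~\ref{lem:closure}(d), the same holds for $M'$. Finally, a neighbourhood of $0$ in $\R^m\times Q'$ is semialgebraically homeomorphic to an open subset of $M'$.
\end{proof}

We now prove $(*)_d$. By Lemma~\ref{lem:closure}(b) and the local form of cubical sets, we may consider
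\[
h\colon X=\R^m\times Q\pto X'=\R^{m'}\times Q',\qquad h(0)=0,
\]
where $Q$ and $Q'$ are cones of dimension at most $d$. We must show that $h$ is accessible near $0$.

Let $S$ be the set of points $x\in X$ such that the pointed spaces $(X,x)$ and $(X,0)$ are locally homeomorphic. Define $S'\subset X'$ in the same way. Partition $X$ into the cells $\R^m\times O$, where $O$ is a relatively open orthant contained in $Q$. Points of the same cell have neighbourhoods which are translates of each other. So $S$ is a union of cells.

Let $e\subset S$ be a cell of the largest dimension, say $k$. Near a point of $e$, the space $X$ has the form $\R^k\times Q_1$ for a cone $Q_1$, with $e$ corresponding to $\R^k\times\{0\}$. The other nearby points lie in cells of higher dimension, and so not in $S$. Since this point belongs to $S$, there is an open embedding $\chi\colon X\pto\R^k\times Q_1$ with $\chi(0)=0$ and
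\begin{equation}\label{eq:chart}
\chi(x)\in\R^k\times\{0\}\iff x\in S\qquad(x\in\dom\chi).
\end{equation}
Thus, near $0$, the set $S$ is closed and is a $k$-manifold. It is invariant under dilations, so it has these properties everywhere. Hence $S=\R^m\times Q_0$ for a cone $Q_0\subset Q$.

Regard $\chi_0=\chi|_S$ as an open embedding $S\pto\R^k$. It is accessible near $0$ by Claim~\ref{cl:mfd}. Put
\[
a=(\chi_0^{-1}\times\id_{Q_1})\circ\chi\colon\ \R^m\times Q\pto\R^m\times(Q_0\times Q_1).
\]
This embedding is the identity near $0$ on $\R^m\times\{0\}$. By the invariance of dimension, $\dim(Q_0\times Q_1)=\dim Q\le d$. So $a$ is accessible near $0$ by Claim~\ref{cl:fix}. Therefore $\chi=(\chi_0\times\id)\circ a$ is accessible near $0$.

The definitions of $S$ and $S'$ are topological. So $\chi'=\chi h^{-1}$ satisfies \eqref{eq:chart} with $X'$ and $S'$ in place of $X$ and $S$. The same argument shows that $\chi'$ is accessible near $0$. Hence so is $h=(\chi')^{-1}\chi$.
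\end{proof}

\section{Final results and remarks}\label{sec:final}

Proposition~\ref{prop:sound} and Theorem~\ref{thm:complete} together give the following.

\begin{thm}\label{thm:main}
A condition is realizable if and only if it is derivable. In particular, the set of realizable conditions is c.e., uniformly in the two spaces.\qed
\end{thm}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Realize $K$ and $L$ with rational vertices. They are homeomorphic if and only if $(K,L,K\times L)$ is realizable. The lower bound in Theorem~\ref{thm:A} is Markov's. For Theorem~\ref{thm:B}, use the condition $(K,L,\{(x,y):|f(x)-y|<\e\})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
It is enough to compute, from a realizable condition $(K,L,\Gamma_0)$, a homeomorphism which satisfies it. We compute realizable conditions $(K,L,\Gamma_i)$ for $i\ge1$ such that $\overline{\Gamma_i}\subset\Gamma_{i-1}$ and all horizontal and vertical sections of $\Gamma_i$ have diameter at most $2^{-i}$. Such a $\Gamma_i$ exists: take a thin neighbourhood of a homeomorphism satisfying the previous condition. By Theorem~\ref{thm:main} and Fact~\ref{fact:tarski}, a search finds one.

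The set $h=\bigcap_i\Gamma_i=\bigcap_i\overline{\Gamma_i}$ is compact and projects onto $K$ and onto $L$. Its sections are singletons, so it is the graph of a homeomorphism. To evaluate $h(x)$ with error less than $\e$, search for an index $i$ and a rational open box $\beta\ni x$ such that $\Gamma_i[\beta\cap K]$ lies in a rational box of diameter less than $\e$. The search ends by compactness. The inverse is computed in the same way.
\end{proof}

\begin{Cor}\label{cor:semialg}
Homeomorphism of locally compact semialgebraic sets defined over $\Q$ is c.e. In particular, this holds for real affine algebraic sets defined over $\Q$.
\end{Cor}
\begin{proof}
Given spaces $X$ and $Y$, find definable one-point compactifications $X^+$ and $Y^+$ by a search. Choose $p>\max(\dim X,\dim Y,0)$. To each compactification attach a $p$-simplex, by one vertex, at the added point. In the resulting compact space, the simplex is the closure of the set of points of local dimension $p$. Its complement is $X$, respectively $Y$. So the two compact spaces are homeomorphic if and only if $X$ and $Y$ are. Apply Theorem~\ref{thm:main}.
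\end{proof}

\subsubsection*{The three constants}

The numbers $\delta_4$, $\delta_5$ and $\delta_6$ are the only data in the algorithm which we have not shown how to compute. Any smaller positive rationals work as well. To write the algorithm down, one would have to follow the proofs of Fact~\ref{fact:approx}(b) quantitatively.

\begin{Question}
What are explicit admissible values of $\delta_4$, $\delta_5$ and $\delta_6$?
\end{Question}

\subsubsection*{Moduli of continuity}

The homeomorphism in Theorem~\ref{thm:C} has a computable modulus of continuity. It is found by an unbounded search, so the proof gives no control on the rate.

\begin{Question}
Do any two homeomorphic finite complexes admit a homeomorphism such that both it and its inverse have a primitive recursive modulus of continuity?
\end{Question}

\end{document}
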